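\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\rd}{{\rm d}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\tri}{|\!|\!|}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\Tor}{{\bf T}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cK}{{\cal K}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Integrability of the Fourier transform of surfaces\\ with arbitrarily degenerate curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical $L^p$-exponent for the Fourier transforms of smooth measures $\mu$ on an arbitrary smooth surface in $\bR^3$. For every $2\le p<\infty$, the integral of $|\wh\mu|^p$ over a ball of radius $R$ is given, up to a factor $R^\e$, by an optimal packing of boxes along the surface. For hypersurfaces in $\bR^{n+1}$ with Gauss curvature $K$, we show that the range $p>2+2/n$ of the sphere persists if and only if $|K|^{-s}$ is locally integrable for all $s<1/n$. As an application we prove the Four Denominator Estimate of Erd\H os and Salmhofer at all energies and with the optimal power of the logarithm.
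\end{abstract}

\section{Introduction}

\subsection{Notations and background}

Let $\Sigma\subset\bR^{n+1}$, $n\ge2$, be a smooth embedded hypersurface without boundary, with surface measure $\rd m$ and Gauss curvature $K$. It need not be compact, so a surface with boundary is covered by passing to its interior. For $f\in C_0^\infty(\Sigma)$ we put $\rd\mu=f\,\rd m$ and
\be
\wh\mu(\xi)=\int_\Sigma e^{i\xi\cdot z}f(z)\,\rd m(z),\qquad \xi\in\bR^{n+1}.
\ee
Our subject is the critical exponent
\be
p_*(\Sigma)=\inf\big\{p\ge2\;:\;\wh\mu\in L^p(\bR^{n+1})\mbox{ for all }f\in C_0^\infty(\Sigma)\big\}.
\ee
We give a geometric formula for $p_*(\Sigma)$ that holds for every smooth surface in $\bR^3$. In every dimension we also prove that
\be
p_*(\Sigma)=2+\frac2n\quad\Longleftrightarrow\quad |K|^{-s}\in L^1_{\rm loc}(\Sigma)\ \mbox{ for all }0<s<\frac1n .
\label{iff}
\ee
The value $2+2/n$ is the smallest possible one. By stationary phase it is attained when $K$ has no zeros.

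Erd\H os and Salmhofer \cite{ES} proved $p_*\le4$ for a class of non-convex surfaces in $\bR^3$, together with the bound $\int_{|\xi|\le R}|\wh\mu|^4\le C(\log R)^{10}$. They assumed that $\nabla K\ne0$ on $\{K=0\}$, that the Gauss map has bounded multiplicity, and that the direction of zero curvature has only finitely many tangencies with $\{K=0\}$, all of first order.

The pointwise decay behind their result is now well understood. Ikromov and M\"uller \cite{IM} proved uniform bounds for surfaces of finite type in terms of Newton polyhedra. Taira \cite{T} applied them to the level surfaces of the lattice Laplacian, and Cuenin and Schippa \cite{CS} gave a short proof of the sharp rate $|\xi|^{-3/4}$ for generic surfaces. Pointwise decay does not identify $p_*$, however. Combined with the Plancherel bound $\int_{|\xi|\le R}|\wh\mu|^2\le CR$, the rate $3/4$ gives only $p_*\le10/3$.

The work closest to ours addresses the integrability directly. Ikromov \cite{I} and Akramova and Ikromov \cite{AI} estimated maximal functions of the type introduced by Randol \cite{R} for certain classes of non-convex hypersurfaces. This improved the theorem of \cite{ES} and gave exact exponents in special cases. Soleeva \cite{So} found the exponent at singularities of type $D_\infty$. Ikromov and Ikromova \cite{II} proved $p_*=3$ near a flat point at which the surface has a simple singularity of multiplicity at most $7$. These results concern particular classes of surfaces. To our knowledge neither a formula for all smooth surfaces nor the criterion \eqref{iff} was known.

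For semialgebraic phases, Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} bounded an oscillatory integral by the measure of its largest stationary set. They also announced that, for semialgebraic sets, this reduces the problem of the critical exponent to the integrability in $\xi$ of the measure of the fullest slab orthogonal to $\xi$. We share with \cite{BGZZ} the use of estimates that depend only on semialgebraic complexity, but we do not use stationary sets.

The natural route to \eqref{iff} would be to interpolate Plancherel's theorem with a pointwise bound $|\xi|^{-n/2}t^{-1/2}$ for the part of $\mu$ where $|K|\sim t$. Gressman \cite{Gre} showed that this bound is false in general, already for the graph of $(z_2+z_1^2)^2$. We show that its $L^p$-consequence is nevertheless true, up to $|\xi|^\e$, for $2\le p<2n/(n-1)$.

Our method is to integrate out one variable at a time. The domain is cut into logarithmically many curved strips. On each strip the integrand is written as a superposition of terms with slightly perturbed phases, for which one-dimensional stationary phase has a negligible error. The outcome is an integral of the same kind in one variable fewer. Averaging over the perturbation keeps the Hessian determinant under control.

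Several ingredients are borrowed. Derivative bounds are obtained from monotonicity as in the Yomdin--Gromov lemma \cite{Gro}. Flat parallelograms, and the passage from polynomials to smooth surfaces by Taylor approximation, appear in the decoupling theorem of Li and Yang \cite{LY}. Testing on boxes is Knapp's argument, and conditions that compare $\mu(Q)$ with the volume of a single box $Q$ are due to Oberlin \cite{Ob}.

The results are stated in Section \ref{sec:results}. Section \ref{sec:semi} contains the two main estimates, for semialgebraic phases. We transfer them to smooth surfaces in Section \ref{sec:smooth} and treat the lattice application in Section \ref{sec:four}.

\subsection{Motivation: The lattice Laplacian}

The $L^4$-bound of \cite{ES} was designed to control recollisions in the Anderson model on $\bZ^3$; see \cite{BDH} for a recent discussion of its role. The relevant surfaces are the level sets of
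\be
e(k)=\sum_{j=1}^3(1-\cos k_j),\qquad k\in\Tor^3=(\bR/2\pi\bZ)^3 .
\ee
The energies $0,2,3,4,6$ are excluded in \cite{ES}. The hardest ones are $2$ and $4$. There the surface has conical points, and $K$ vanishes to second order along straight lines. Even away from the conical points the decay rate is only $1/2$ (see \cite{T}), which just fails to give $L^4$ by interpolation. A bound that depends only on the distribution function of $K$ allows us to treat all energies at once.

\section{Statement of the main results}\label{sec:results}

\subsection{Theorems on the integrability of the Fourier transform}

A {\it box} is a closed, non-degenerate parallelepiped $Q\subset\bR^{n+1}$ of any shape and orientation. We write $|Q|$ for its volume and $tQ$ for its dilate by $t$ about its center. A {\it packing} is a finite family of boxes $Q_j$ whose doubles $2Q_j$ are pairwise disjoint. We write $U\Subset\Sigma$ if $U$ is a non-empty, open, relatively compact subset of $\Sigma$. For such $U$ and $R\ge1$ we define
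\be
W_p(U,R)=\sup\sum_j\frac{m(U\cap Q_j)^p}{|Q_j|},
\label{Wdef}
\ee
where the supremum is over all packings in which every box contains a ball of radius $1/R$. The supremum over all packings is denoted by $W_p(U)$.

\begin{theorem}\label{thm:box}
Let $\Sigma\subset\bR^3$ be any smooth surface, $U\Subset\Sigma$ and $2\le p<\infty$.

i) If $f\in C_0^\infty(U)$, then for every $\e>0$
\be
\int_{|\xi|\le R}|\wh\mu(\xi)|^p\,\rd\xi\le C_\e R^\e\,W_p(U,R),\qquad R\ge1 .
\label{upper}
\ee

ii) If $f\in C_0^\infty(\Sigma)$ and $f\ge\one_U$, then
\be
\int_{|\xi|\le R}|\wh\mu(\xi)|^p\,\rd\xi\ge c\,W_p(U,R),\qquad R\ge1 .
\label{lower}
\ee
The positive constants $C_\e$ and $c$ do not depend on $R$. Part ii) holds for hypersurfaces in every dimension.
\end{theorem}

For a closed surface with a positive density, both parts apply with $U=\Sigma$.

\begin{corollary}\label{cor:exp}
For every smooth surface $\Sigma\subset\bR^3$,
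\be
p_*(\Sigma)=\inf\big\{2\le p<\infty\;:\;W_p(U)<\infty\mbox{ for all }U\Subset\Sigma\big\},
\label{formula}
\ee
with the convention $\inf\emptyset=\infty$.
\end{corollary}

The next theorem involves only the Gauss curvature.

\begin{theorem}\label{thm:curv}
Let $\Sigma\subset\bR^{n+1}$, $n\ge2$, be any smooth hypersurface.

i) If $|K|^{-s}\in L^1_{\rm loc}(\Sigma)$ with $0<s<1/(n-1)$, then for all $f\in C_0^\infty(\Sigma)$ and $\e>0$
\be
\int_{R\le|\xi|\le2R}|\wh\mu(\xi)|^{2+2s}\,\rd\xi\le C_\e R^{1-ns+\e},\qquad R\ge1 .
\label{avg}
\ee

ii) If $|K|^{-s}\in L^1_{\rm loc}(\Sigma)$ with $0<s\le1/n$, then
\be
p_*(\Sigma)\le1+\frac2n+\frac1{ns}.
\label{ps}
\ee

iii) One always has $p_*(\Sigma)\ge2+2/n$. Equality holds if and only if $|K|^{-s}\in L^1_{\rm loc}(\Sigma)$ for all $0<s<1/n$.
\end{theorem}

The bound \eqref{avg} says that, in the $L^{2+2s}$-mean and up to $R^\e$, the function $\wh\mu$ decays at the rate $R^{-n/2}$ of the sphere.

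\medskip
{\it Remark 1:} If $K$ vanishes to order at most $k$ at every point, then $|K|^{-s}\in L^1_{\rm loc}$ for $s<1/k$. Hence a surface in $\bR^3$ has $\wh\mu\in L^{3+\beta}$ for all $\beta>0$ as soon as $K$ vanishes to order at most two. This includes the surfaces of \cite{ES}, without their assumptions on the Gauss map and on tangential points. It also includes the surfaces with non-degenerate critical points of $K$ on $\{K=0\}$, whose study was proposed in Remark 1 of \cite{ES}.

\medskip
{\it Remark 2:} At a flat point whose cubic Taylor term is not the cube of a linear form, $K$ vanishes to order exactly two. So $p_*=3$ near every singularity of type $D_k$, $4\le k\le\infty$. On the other hand, part iii) gives $p_*>3$ for the graph of $z_1^5+z_2^3$, where $|K|\sim|z_1^3z_2|$ near the origin.

\medskip
{\it Remark 3:} The exponent in \eqref{ps} is sharp. For the graph of $|z|^d$ with even $d\ge n+2$, every $s<1/(d-2)$ is allowed, so $p_*\le1+d/n$. A single box of size $r\times\cdots\times r\times r^d$ in \eqref{lower} gives the reverse inequality.

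\medskip
{\it Remark 4:} We make no claim at the endpoint $p=p_*$, and we prove \eqref{upper} only in $\bR^3$. Some loss in \eqref{upper} is unavoidable. On the sphere, the Stein--Tomas theorem gives $m(Q)^2\le C|Q|$, so $W_3<\infty$, whereas $\int_{|\xi|\le R}|\wh\mu|^3$ grows like $\log R$.

\subsection{The Four Denominator Estimate at all energies}

For $\alpha\in\bR$, $\eta>0$ and $k_0\in\Tor^3$ let $h(k)=|\alpha-e(k)+i\eta|^{-1}$ and
\be
I_{\alpha,\eta}(k_0)=\int_{(\Tor^3)^3}h(k)h(k')h(k'')h(k+k'+k''-k_0)\,\rd k\,\rd k'\,\rd k''.
\ee

\begin{theorem}\label{thm:four}
There is a universal constant $C$ such that for $0<\eta\le\frac12$
\be
\sup_{\alpha\in\bR}\ \sup_{k_0\in\Tor^3}I_{\alpha,\eta}(k_0)\le C|\log\eta|^4 .
\ee
The power $4$ cannot be lowered for any $\alpha\in(0,6)$.
\end{theorem}

Theorem 2.4 of \cite{ES} gives $C_\Lambda|\log\eta|^{14}$ when $\alpha$ has distance at least $\Lambda$ from $\{0,2,3,4,6\}$. Away from the critical values of $e$, the power $4$ can also be deduced from the decay estimates in \cite{T,CS}. The new point is the uniformity in $\alpha$.

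\section{Estimates for semialgebraic phases}\label{sec:semi}

For a function $g$ on $\bR^n$ let $\cF g(\xi)=\int e^{-i\xi\cdot z}g(z)\,\rd z$ and $\tri g\tri_p=\|\cF g\|_{L^p}$. For $2\le p<\infty$, Plancherel's theorem and Young's inequality give
\be
\tri g\tri_p^p\le C|S|^{p-1}\quad\mbox{if }|g|\le\one_S,\qquad\qquad
\tri g_1g_2\tri_p\le C\tri g_1\tri_1\tri g_2\tri_p .
\label{basic}
\ee

A semialgebraic set has {\it complexity at most $D$} if it is a Boolean combination of at most $D$ sets $\{P>0\}$, where the $P$ are real polynomials of degree at most $D$. Their coefficients are unrestricted. The complexity of a function is that of its graph.

We fix parameters $\Omega=(n,p,A,B,D,\e)$ with $n\ge1$, $2\le p<\infty$, $A,B,D\ge1$ and $0<\e\le1$, and we let $\lambda\ge2$. In this section the constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $\Omega$. A set or function is {\it tame} if it is semialgebraic of complexity $O(1)$. A pair $(E,\phi)$ is {\it admissible} if $E\subset[-1,1]^n$ and $\phi:E\to\bR$ have complexity at most $D$ and $|\phi|\le\lambda^A$. The Hessian $\phi''$ then exists almost everywhere on $E$.

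\begin{proposition}\label{prop:hess}
Let $p=2+2\sigma$ with $0<\sigma<1$ and $(n-1)\sigma<1$. Then every admissible pair satisfies
\be
\tri\one_Ee^{i\phi}\tri_p^p\lesssim\lambda^\e\int_E|\det\phi''(z)|^{-\sigma}\,\rd z+\lambda^{-B}.
\ee
\end{proposition}

\begin{proposition}\label{prop:box}
Let $n=2$. For every admissible pair there are finitely many parallelograms $T_j$ with pairwise disjoint doubles, and affine functions $\ell_j$, such that
\be
\tri\one_Ee^{i\phi}\tri_p^p\lesssim\lambda^\e\sum_j\frac{\big|\{z\in E\cap T_j:|\phi(z)-\ell_j(z)|\le1\}\big|^p}{|T_j|}+\lambda^{-B}.
\label{boxbound}
\ee
\end{proposition}

Both statements are trivial for $\lambda=O(1)$, so we assume that $\lambda$ is large in terms of $\Omega$. We set $N=\lambda^\e$. Since $\e$ is arbitrary, it is enough to prove them with $N^{6p}$ in place of $\lambda^\e$.

\subsection{Dyadic decomposition}

We write $z=(x,y)\in\bR^{n-1}\times\bR$. The space $\bR^0$ is a point of measure one. We use three standard facts; see \cite{BCR} and Chapters 2, 3 and 7 of \cite{vdD}. The uniformity in them follows by treating the coefficients of the polynomials as additional variables.

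\begin{itemize}
\item[(S1)] Sets and functions defined from tame ones by a first order formula of bounded length are tame (Tarski--Seidenberg). This covers slices, projections, interiors, derivatives and inverse functions.
\item[(S2)] A tame subset of $\bR$ has $O(1)$ connected components. The boundary of a tame subset of $\bR^n$ has measure zero.
\item[(S3)] Let $r=O(1)$ and let $\phi$ be a tame function on a bounded tame set $E$. Up to a null set, $E$ is a disjoint union of $O(1)$ tame cells
$$\{x\in X,\ \psi_-(x)<y<\psi_+(x)\},\qquad X\mbox{ open},\quad\psi_\pm\in C^r(X).$$
On each cell, $\phi$ is $C^r$ and each of its derivatives of order at most $r$ has constant sign ($+$, $-$ or $0$).
\end{itemize}

If a $C^k$ function satisfies $|g^{(k)}|\ge b$ on an interval of length $d$, then a $k$-th finite difference shows that
\be
b\,d^k\le C_k\sup|g| .
\label{fd}
\ee
Together with (S2) this gives, for a tame $C^2$ function $g$ on an open subset of $\bR$,
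\be
\big|\{|g''|\ge b\}\big|\lesssim\big(b^{-1}\sup|g|\big)^{1/2}.
\label{large}
\ee

Let $r\ge4$ be an integer. It will be fixed in terms of $\Omega$ in Lemma \ref{lemma:stat}. The implicit constants may depend on $r$, but the exponents of $\lambda$ below do not.

\begin{lemma}\label{lemma:strips}
Let $(E,\phi)$ be admissible. Then $\one_E=\chi_\infty+\sum_j\chi_j$ almost everywhere, where the sum has $O(\log^3\lambda)$ terms, and $0\le\chi_\infty\le1$ vanishes outside a set of measure $O(\lambda^{-B})$. For each $\chi=\chi_j$ there are a tame open set $X$, a tame function $\psi\in C^r(X)$ and numbers $\lambda^{-2B}\le w\le1$, $1\le b\le\lambda^{A+2B}$ with the following properties. Put
$$
v=\frac{y-\psi(x)}w,\qquad S=\{(x,y):x\in X,\ |v|<4\}.
$$

i) $\chi$ is tame and vanishes outside $\{x\in X,\ |v|\le1\}$. It is $C^r$ in $y$, with $|\partial_y^k\chi|\lesssim w^{-k}$ for $0\le k\le r$.

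ii) $S\subset E$ and $\phi\in C^r(S)$. On $S$ the sign of $\phi_{yy}$ is constant, and
$$
b\le\max\{1,|\phi_{yy}|\}<2b,\qquad|\partial_y^k\phi|\lesssim b\,w^{2-k}\quad(2\le k\le r).
$$
\end{lemma}

{\it Proof.} Everything that we discard is collected in $\chi_\infty$. After removing a null set, $E$ is open and $\phi$ is $C^2$. By \eqref{large}, the set where $|\phi_{yy}|\ge\lambda^{A+2B}$ has measure $O(\lambda^{-B})$, and we discard it. We split the rest according to $b\le\max\{1,|\phi_{yy}|\}<2b$ with $b=1,2,4,\dots$, and apply (S3), with $r+1$ derivatives, to each part. We then split the base of each cell according to $l<\psi_+-\psi_-\le2l$ with dyadic $l$. We discard the parts with $l<\lambda^{-B}$ and replace each remaining base by its interior $X$. This leaves $O(\log^2\lambda)$ cells.

Choose a Whitney partition of unity $\sum_i\beta_i=1$ on $(0,1)$ with bounded overlap. Here $\beta_i\ge0$ is supported in $[t_i-d_i,t_i+d_i]$, where $10d_i\le{\rm dist}(t_i,\{0,1\})\lesssim d_i$, and $|\beta_i^{(k)}|\lesssim d_i^{-k}$ for $k\le r$. We take the $\beta_i$ to be differences of rescaled copies of one piecewise polynomial $C^r$ step function, so that they are tame. On each cell we use the functions
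$$
\chi(x,y)=\one_X(x)\,\beta_i\Big(\frac{y-\psi_-(x)}{\psi_+(x)-\psi_-(x)}\Big).
$$
Those with $d_i<\lambda^{-B}$ are discarded. Over all cells they occupy a set of measure $O(\lambda^{-B})$, and $O(\log\lambda)$ functions remain on each cell.

Put $\psi=\psi_-+t_i(\psi_+-\psi_-)$ and $w=2ld_i$. Then i) holds. Since $|\psi-\psi_\pm|\ge5w$, every point of $S$ has vertical distance at least $w$ from both ends of the cell. For $2\le k\le r$, the function $|\partial_y^k\phi|$ is monotone in $y$ on the cell, because $\partial_y^k\phi$ and $\partial_y^{k+1}\phi$ have constant signs. Its value at a point of $S$ is therefore a lower bound for it on an interval of length $w$. Applying \eqref{fd} to $\phi_{yy}$ gives ii). $\;\;\Box$

\subsection{Perturbation of the phase}

Stationary phase in $y$ is not accurate on a strip with $bw^2\lesssim1$. We remedy this by adding a quadratic polynomial in $v$. For each strip $S$ let $\pm$ be the sign of $\phi_{yy}$, with $+$ if $\phi_{yy}=0$. Define on $S$
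\be
\wt\phi=\phi\pm\tfrac12Mv^2+\tau v,\qquad N\le M\le2N,\quad|\tau|\le N^2 .
\ee
The average over $(M,\tau)$ in this rectangle is denoted by $\bE$. With $\rho=(b+Nw^{-2})^{-1/2}$ we have $\rho\le N^{-1/2}w$, and on $S$
\be
\tfrac12\rho^{-2}\le|\wt\phi_{yy}|\le2\rho^{-2},\qquad
|\partial_y^k\wt\phi|\lesssim\rho^{-2}w^{2-k}\ \ (2\le k\le r),\qquad
|\wt\phi-\phi|\lesssim N^2 .
\label{tilde}
\ee

\begin{lemma}\label{lemma:chirp}
With the maximum taken over the pieces $\chi=\chi_j$ of Lemma \ref{lemma:strips},
\be
\tri\one_Ee^{i\phi}\tri_p^p\lesssim N^{3p}\max_\chi\ \bE\,\tri\chi e^{i\wt\phi}\tri_p^p+\lambda^{-B}.
\ee
\end{lemma}

{\it Proof.} Let $\beta\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$, and write
$$\beta(v)e^{\mp iMv^2/2}=\int_\bR c_M(\tau)e^{i\tau v}\,\rd\tau .$$
Integration by parts gives $|c_M(\tau)|\le C_k\min\{1,(N/|\tau|)^k\}$ for every $k$. Since $\beta(v)=1$ wherever $\chi\ne0$,
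$$
\chi e^{i\phi}=\int_\bR c_M(\tau)\,\chi\, e^{i(\phi\pm Mv^2/2+\tau v)}\,\rd\tau .
$$
By \eqref{basic}, the range $|\tau|>N^2$ contributes $O(N^{2-k})$ to the norm. We apply Minkowski's inequality to the rest, average over $M$ and use H\"older's inequality. This gives
$$
\tri\chi e^{i\phi}\tri_p\lesssim N^2\big(\bE\,\tri\chi e^{i\wt\phi}\tri_p^p\big)^{1/p}+N^{2-k}.
$$
Now take $k$ large, sum over the $O(\log^3\lambda)$ pieces, and estimate the term with $\chi_\infty$ by \eqref{basic}. $\;\;\Box$

\subsection{A stationary phase lemma}

Fix a piece $\chi$ and a pair $(M,\tau)$. By \eqref{tilde}, the map $(x,y)\mapsto(x,\wt\phi_y(x,y))$ is a $C^{r-1}$ diffeomorphism of $\{x\in X,\ |v|<2\}$ onto a tame open set $G$. We write its inverse as $(x,\zeta)\mapsto(x,Y(x,\zeta))$ and introduce the partial Legendre transform
$$
\Phi(x,\zeta)=\wt\phi\big(x,Y(x,\zeta)\big)-\zeta\,Y(x,\zeta).
$$
The functions $Y$ and $\Phi$ are tame and of class $C^3$. Implicit differentiation gives $\Phi_{xx}=\wt\phi_{xx}-\wt\phi_{xy}\wt\phi_{yx}/\wt\phi_{yy}$ and
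\be
\Phi_\zeta=-Y,\qquad\det\Phi_{xx}=\frac{\det\wt\phi''}{\wt\phi_{yy}},
\label{legendre}
\ee
where the derivatives of $\wt\phi$ are evaluated at $(x,Y)$.

By the mean value theorem, $|\phi_y|\le\lambda^A/w$ somewhere on each vertical segment of $S$. Hence there is an exponent $A'$, depending only on $A$ and $B$, such that
\be
w\rho^{-2}\le\lambda^{A'},\qquad|\zeta|+|\Phi(x,\zeta)|\le\lambda^{A'}\quad\mbox{on }G .
\label{Aprime}
\ee
For a tame set $H\subset G$ we put $H_\zeta=\{x:(x,\zeta)\in H\}$ and
\be
{\cal J}(H)=\rho^p\int_\bR\tri\one_{H_\zeta}e^{i\Phi(\cdot,\zeta)}\tri_p^p\,\rd\zeta ,
\ee
where the norm is taken in $x\in\bR^{n-1}$.

\begin{lemma}\label{lemma:stat}
If $r$ is large enough in terms of $\Omega$, then there is a tame set $G'\subset G$ with
\be
\tri\chi e^{i\wt\phi}\tri_p^p\lesssim{\cal J}(G')+N^{-3p}\lambda^{-B}.
\ee
\end{lemma}

{\it Proof.} The left side equals $\int\tri F(\cdot,\zeta)\tri_p^p\,\rd\zeta$, where $F=0$ for $x\notin X$ and otherwise
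$$
F(x,\zeta)=\int\chi\,e^{i(\wt\phi-\zeta y)}\,\rd y=w\int\chi(x,\psi(x)+wv)\,e^{i\Lambda g(v)}\,\rd v .
$$
Here $\Lambda=w^2\rho^{-2}\ge N$, and $g(v)=\Lambda^{-1}(\wt\phi-\zeta y)$ with $y=\psi(x)+wv$. By \eqref{tilde}, on $(-4,4)$ we have $\frac12\le|g''|\le2$ and $|g^{(j)}|\lesssim1$ for $2\le j\le r$. The amplitude is supported in $[-1,1]$ and bounded in $C^r$. Let $r=3k+1$.

Suppose first that $(x,\zeta)\in G$. Then $g$ has exactly one critical point $v_0$, it lies in $(-2,2)$, and $\Lambda g(v_0)=\Phi(x,\zeta)$. Moreover $g-g(v_0)$ is bounded in $C^r$. The stationary phase expansion with uniform remainder (Theorem 7.7.5 of \cite{H}) gives
$$
F(x,\zeta)=w\Lambda^{-1/2}q(x,\zeta)e^{i\Phi(x,\zeta)}+O(\Lambda^{-k}).
$$
The coefficient $q$ is $|g''(v_0)|^{-1/2}$ times a fixed polynomial in $\Lambda^{-1}$, $1/g''(v_0)$ and the derivatives of $g''$ and of the amplitude at $v_0$. Thus $q=O(1)$, and its real and imaginary parts are tame by (S1). Note that $w\Lambda^{-1/2}=\rho$.

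Suppose next that $(x,\zeta)\notin G$. Then $g'$ has no zero in $(-2,2)$, so $|g'|\ge\frac12$ on $[-1,1]$. Since $g'=\rho^2w^{-1}(\wt\phi_y-\zeta)$, the bounds \eqref{Aprime} improve this to $|g'|\gtrsim1+\lambda^{-A'}|\zeta|$. We integrate by parts $k$ times. Together, the two cases give
$$
F=\rho\,q\,\one_Ge^{i\Phi}+O\Big(N^{-k}\big(1+\lambda^{-A'}|\zeta|\big)^{-k}\one_X\Big).
$$
By \eqref{basic}, the remainder contributes $O(N^{-kp}\lambda^{A'})$. As $A'$ does not depend on $r$, we can fix $k$ so that this is $O(N^{-3p}\lambda^{-B})$.

Finally, write $q=\sum_{j=0}^3i^jq_j$ with tame functions $0\le q_j\le C$, and $q_j=\int_0^C\one_{\{q_j>t\}}\,\rd t$. By Minkowski's inequality, the main term contributes at most a constant times $\sup_{j,t}{\cal J}(\{q_j>t\})$. We take for $G'$ one of these sets that attains at least half of the supremum. $\;\;\Box$

\subsection{Proof of Proposition \ref{prop:hess}}

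We need an elementary bound on negative powers of polynomials.

\begin{lemma}\label{lemma:poly}
Let $P$ be a polynomial in one variable of degree at most $d$, and let $\sigma>0$, $d\sigma<1$. If $I$ is an interval contained in $[-10|I|,10|I|]$, then
$$
\frac1{|I|}\int_I|P(t)|^{-\sigma}\,\rd t\le C_{d,\sigma}|P(0)|^{-\sigma}.
$$
\end{lemma}

{\it Proof.} We factor $P$ and use H\"older's inequality. It then suffices to bound the mean of $|t-t_0|^{-d\sigma}$ over $I$ by $C|t_0|^{-d\sigma}$ for every complex $t_0$. If $|t_0|\ge20|I|$, then $|t-t_0|\ge|t_0|/2$ on $I$. Otherwise the mean is at most $C|I|^{-d\sigma}\le C'|t_0|^{-d\sigma}$. $\;\;\Box$

\medskip
We prove the proposition by induction on $n$, for all $A,B,D,\e$ simultaneously. For $n=0$ it is trivial if the empty determinant is read as $1$.

Let $n\ge1$, and fix $\chi$ and $(M,\tau)$. The pairs $(G'_\zeta,\Phi(\cdot,\zeta))$ are admissible in dimension $n-1$, with exponent $A'$ and complexity $O(1)$. We apply the induction hypothesis with $B+A'+3p$ in place of $B$ and integrate over $|\zeta|\le\lambda^{A'}$. This yields
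$$
{\cal J}(G')\lesssim N\rho^p\int_G|\det\Phi_{xx}|^{-\sigma}\,\rd x\,\rd\zeta+N^{-3p}\lambda^{-B}.
$$
We return to the variable $y$. By \eqref{tilde} and \eqref{legendre}, $\rd\zeta\sim\rho^{-2}\rd y$ and $|\det\Phi_{xx}|\sim\rho^2|\det\wt\phi''|$. The powers of $\rho$ cancel because $p=2+2\sigma$. Lemma \ref{lemma:stat} therefore gives
\be
\tri\chi e^{i\wt\phi}\tri_p^p\lesssim N\int_S|\det\wt\phi''|^{-\sigma}\,\rd z+N^{-3p}\lambda^{-B}.
\label{beforeavg}
\ee

It remains to average over $(M,\tau)$. At a fixed point of $S$ let
$$
P(t_1,t_2)=\det\big(\phi''+t_1\,\nabla v\otimes\nabla v+t_2\,v''\big),
$$
so that $\det\wt\phi''=P(\pm M,\tau\pm Mv)$. The last row and column of $v''$ vanish, since $w$ is constant. Hence $P$ has degree at most $n-1$ in $t_2$. Also, $P(t_1,0)$ has degree at most one. We apply Lemma \ref{lemma:poly} first in $\tau$, using $|Mv|\le8N$, and then in $M$:
$$
\bE\,|\det\wt\phi''|^{-\sigma}\lesssim\frac1N\int_N^{2N}|P(\pm M,0)|^{-\sigma}\,\rd M\lesssim|P(0,0)|^{-\sigma}=|\det\phi''|^{-\sigma}.
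$$
Together with \eqref{beforeavg}, Lemma \ref{lemma:chirp} and $S\subset E$, this completes the induction. $\;\;\Box$

\subsection{Proof of Proposition \ref{prop:box}}

Now $x$ is a real variable. By Lemmas \ref{lemma:chirp} and \ref{lemma:stat} we can fix $\chi$, $(M,\tau)$ and $G'$ so that $\tri\one_Ee^{i\phi}\tri_p^p\lesssim N^{3p}{\cal J}(G')+\lambda^{-B}$.

We decompose $G'$ according to the conditions
\be
\kappa\le\max\{1,|\Phi_{xx}|\}<2\kappa,\qquad\gamma\le\max\{\rho,|Y_{xx}|\}<2\gamma,
\label{kg}
\ee
where $\kappa$ and $\gamma/\rho$ run through $1,2,4,\dots$. We split each part further according to the dyadic length of the connected components of its slices $\{\zeta={\rm const}\}$. All these sets are tame by (S1).

Let $A''$ be a large exponent. We discard the parts where $\kappa$ or $\gamma$ exceeds $\lambda^{A''}$, and then the components shorter than $\lambda^{-A''}$. By \eqref{large}, \eqref{Aprime}, $|Y|\le1$ and (S2), the slices of the discarded set have measure $O(\lambda^{(A'-A'')/2})$. By \eqref{basic} and \eqref{Aprime}, its contribution to ${\cal J}$ is $O(N^{-3p}\lambda^{-B})$ if $A''$ is large in terms of $\Omega$.

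Only $O(\log^3\lambda)$ parts remain, so one of them, say $H$, satisfies
$$\tri\one_Ee^{i\phi}\tri_p^p\lesssim N^{4p}{\cal J}(H)+\lambda^{-B}.$$
On $H$ we have \eqref{kg}, and for some $l>0$ every slice $H_\zeta$ consists of $O(1)$ intervals with lengths in $[l,2l)$. Put
$$L=\min\{l,\kappa^{-1/2}\}\le1 .$$
Van der Corput's lemma and the trivial estimate give $\tri\one_{H_\zeta}e^{i\Phi(\cdot,\zeta)}\tri_\infty\lesssim L$. By Plancherel's theorem we conclude that
\be
\tri\one_Ee^{i\phi}\tri_p^p\lesssim N^{4p}\rho^pL^{p-2}|H|+\lambda^{-B}.
\label{HL}
\ee

We now construct the parallelograms. A {\it segment} is a pair $(J,\zeta)$, where $J$ is a closed interval of length $L/4$ with $2J\subset H_\zeta$. Let $y_0(x)$ be the tangent line of $Y(\cdot,\zeta)$ at the center of $J$. By \eqref{kg}, $|Y(x,\zeta)-y_0(x)|\le\gamma L^2$ on $2J$. To the segment we attach the parallelogram
$$
T=\big\{(x,y):x\in J,\ |y-y_0(x)|\le\rho+\gamma L^2\big\}.
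$$
It contains the curved set $\{x\in J,\ |y-Y(x,\zeta)|\le\rho\}$, which lies in $S\subset E$ and has area $\rho L/2$. On this set $|\wt\phi-\zeta y-\Phi(x,\zeta)|\le1$ by \eqref{tilde}. Since $\kappa L^2\le1$, the function $\Phi(\cdot,\zeta)$ is within $1$ of an affine function on $J$. Thus $\phi$ is within $O(N^2)$ of an affine function on the curved set. Choosing the constant term by the pigeonhole principle, we find an affine function $\ell$ with
\be
\frac{\big|\{z\in E\cap T:|\phi-\ell|\le1\}\big|^p}{|T|}\gtrsim N^{-2p}\frac{(\rho L)^p}{L(\rho+\gamma L^2)}.
\label{oneT}
\ee
In view of \eqref{HL} and \eqref{oneT}, it suffices to find
\be
\gtrsim\ \frac{(\rho+\gamma L^2)\,|H|}{L}
\label{count}
\ee
segments whose parallelograms have disjoint doubles.

\bigskip\noindent
{\it Case 1: $\gamma L^2\le\rho$.} On $2T$ we have $x\in2J$ and $|y-Y(x,\zeta)|\le5\rho\le w$. Hence $2T\subset S$, and $|\wt\phi_y-\zeta|\le10/\rho$ on $2T$. Two segments therefore give disjoint doubles if their values of $\zeta$ differ by at least $21/\rho$.

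By averaging over $\zeta_0$, there is a progression $\zeta_k=\zeta_0+21k/\rho$, $k\in\bZ$, with $\sum_k|H_{\zeta_k}|\ge\rho|H|/21$. The components of $H_{\zeta_k}$ have length at least $L$. So $H_{\zeta_k}$ contains $\gtrsim|H_{\zeta_k}|/L$ disjoint closed intervals $2J$ of length $L/2$. In total we obtain $\gtrsim\rho|H|/L$ segments, which is \eqref{count}.

\bigskip\noindent
{\it Case 2: $\gamma L^2>\rho$.} Here $\gamma>\rho$, so \eqref{legendre} and \eqref{kg} give on $H$
$$
|\partial_\zeta\Phi_{xx}|=|Y_{xx}|\ge\gamma,\qquad|\Phi_{xx}|\le2L^{-2}.
$$
For fixed $x$, the set $\{\zeta:(x,\zeta)\in H\}$ therefore consists of $O(1)$ intervals of length at most $4/(\gamma L^2)$. Consequently the projection of $H$ to the $x$-axis has measure $\gtrsim\gamma L^2|H|$. It contains $\gtrsim\gamma L|H|$ points $x_j$ at mutual distances at least $3L$.

Choose $\zeta_j$ with $x_j\in H_{\zeta_j}$. The component of $x_j$ in $H_{\zeta_j}$ has length at least $L$, so there is a segment $(J_j,\zeta_j)$ with $2J_j\subset[x_j-L,x_j+L]$. The doubles of the corresponding parallelograms have disjoint projections to the $x$-axis. This gives \eqref{count} and proves \eqref{boxbound}. $\;\;\Box$

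\section{Proof of Theorems \ref{thm:box} and \ref{thm:curv}}\label{sec:smooth}

\subsection{The lower bound}

We prove \eqref{lower} in $\bR^{n+1}$. Let $\varphi\ge0$ be a Schwartz function that is positive on the closed unit ball and whose Fourier transform is supported in the unit ball. Put $g=\mu*\big(R^{n+1}\varphi(R\,\cdot)\big)\ge0$. Then $\|\cF g\|_p^p\le C\int_{|\xi|\le R}|\wh\mu|^p$.

Let $(Q_j)$ be a packing as in \eqref{Wdef}. Choose functions $\beta_j$ with $\one_{\frac32Q_j}\le\beta_j\le\one_{2Q_j}$ that are affine images of one smooth bump function. Then $\|\cF\beta_j\|_1\le C$, and the $\beta_j$ have disjoint supports. Hence the linear map
$$F\mapsto\Big(\int\beta_j\,\cF^{-1}F\Big)_j$$
is bounded from $L^\infty$ to $\ell^\infty$, and from $L^2$ to $\ell^2$ with weights $|Q_j|^{-1}$. The Riesz--Thorin theorem gives
$$
\sum_j\frac1{|Q_j|}\Big(\int\beta_j\,g\Big)^p\le C\|\cF g\|_p^p .
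$$
By symmetry and convexity, $Q_j$ contains the ball of radius $1/R$ about its center. So $\frac32Q_j$ contains the $1/(2R)$-neighborhood of $Q_j$, and $\int\beta_jg\ge c\,m(U\cap Q_j)$. This proves \eqref{lower}. $\;\;\Box$

\medskip
For large $R$, one can pack $\sim R^{n/2}$ boxes tangent to $U$, each with $n$ sides $\sim R^{-1/2}$ and thickness $\sim R^{-1}$. Therefore
\be
W_p(U,R)\ge c\,R^{\,n+1-np/2}.
\label{caps}
\ee
With \eqref{lower} this shows that $p_*\ge2+2/n$.

\subsection{Reduction to polynomials}

For the upper bounds we may assume that $f$ is real. After a partition of unity and rigid motions, $\mu$ is a finite sum of measures $\nu$ with
\be
\wh\nu(-\xi',\lambda)=\cF\big(ae^{i\lambda u}\big)(\xi'),\qquad\xi'\in\bR^n,\quad\lambda\in\bR .
\label{chart}
\ee
Here $V\subset[-1,1]^n$ is open, $a\in C_0^\infty(V)$ and $u\in C_0^\infty(\bR^n)$ are real, and the graph of $u$ over $V$ lies in a prescribed neighborhood $U\Subset\Sigma$ of the support of $f$. On $V$ we have $|\det u''|\sim|K|$. By complex conjugation it suffices to consider $\lambda>0$, and bounded values of $\lambda$ are covered by \eqref{basic}.

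In the next two lemmas, the constants depend only on $n$, on the exponents, on bounds for finitely many derivatives of $a$ and $u$, and on a lower bound for ${\rm dist}({\rm supp}\,a,\partial V)$.

\begin{lemma}\label{lemma:taylor}
Let $2\le p<\infty$ and $0<\e\le1$. For large $\lambda$ there are a cube $E\subset V$ of side $\lambda^{-\e}$ and a polynomial $P$ of degree at most $d(n,\e)$ such that
$$
\|u-P\|_{C^2(E)}\le\lambda^{-n},\qquad\tri ae^{i\lambda u}\tri_p\le C\lambda^{n\e}\tri\one_Ee^{i\lambda P}\tri_p .
$$
\end{lemma}

{\it Proof.} Cover the support of $a$ by $O(\lambda^{n\e})$ grid cubes $E\subset V$ of side $\lambda^{-\e}$. Let $P$ be the Taylor polynomial of $u$ at the center of $E$, of degree so large that $\|u-P\|_{C^{n+1}(2E)}\le\lambda^{-n}$. Let $\beta_E$ be a rescaled bump function that equals $1$ on $E$ and is supported in $2E$. After rescaling $E$ to unit size, $g=\beta_E\,a\,e^{i\lambda(u-P)}$ is bounded in $C^{n+1}$. The norm $\tri\cdot\tri_1$ is dilation invariant, so $\tri g\tri_1\le C$. Since $\one_Eae^{i\lambda u}=g\,\one_Ee^{i\lambda P}$, the claim follows from \eqref{basic} by choosing the cube with the largest contribution. $\;\;\Box$

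\begin{lemma}\label{lemma:sub}
Let $0<s\le\sigma<1/(n-1)$ and $p=1+2\sigma+\sigma/s$. Suppose that for some $\Gamma\ge1$
\be
\big|\{z\in V:|\det u''(z)|\le t\}\big|\le\Gamma t^s\qquad\mbox{for all }t>0 .
\label{sublevel}
\ee
Then for every $\e>0$ and $\lambda\ge1$
\be
\tri ae^{i\lambda u}\tri_p^p\le C\,\Gamma^{\sigma/s}\lambda^{-n\sigma+\e}.
\ee
\end{lemma}

{\it Proof.} We may assume that $\lambda$ is large. Take $E$ and $P$ from Lemma \ref{lemma:taylor}. Split $E$ into $E_0=\{|\det P''|<\lambda^{-n}\}$ and $O(\log\lambda)$ sets $E_t=\{t\le|\det P''|<2t\}$, where $t=2^j\lambda^{-n}$, $j\ge0$. Since $|\det P''-\det u''|\le C\lambda^{-n}$ on $E$, we have $|E_0|\le C\Gamma\lambda^{-ns}$ and $|E_t|\le C\Gamma t^s$. By \eqref{basic} and $p-1\ge\sigma/s$,
$$
\tri\one_{E_0}e^{i\lambda P}\tri_p^p\le C|E_0|^{\sigma/s}\le C\Gamma^{\sigma/s}\lambda^{-n\sigma}.
$$
The pairs $(E_t,\lambda P)$ are admissible with $A=2$ and $D=D(n,\e)$. Put $q=2+2\sigma$, so that $p-q=\sigma/s-1\ge0$. We combine Proposition \ref{prop:hess} for the exponent $q$ with the trivial bound $\tri\one_{E_t}e^{i\lambda P}\tri_\infty\le|E_t|$:
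$$
\tri\one_{E_t}e^{i\lambda P}\tri_p^p\le C|E_t|^{p-q}\Big(\lambda^\e(\lambda^nt)^{-\sigma}|E_t|+\lambda^{-n}\Big)\le C\Gamma^{\sigma/s}\lambda^{-n\sigma+\e}.
$$
We sum the norms of the pieces and rename $\e$. $\;\;\Box$

\subsection{The upper bound}

We prove \eqref{upper}. Let $n=2$ and let $\lambda$ be large. Apply Lemma \ref{lemma:taylor}, and then Proposition \ref{prop:box} with $B=p$ to the pair $(E,\lambda P)$. Write the resulting affine functions as $\lambda\ell_j$ and put
$$E_j=\{z\in E\cap T_j:|u(z)-\ell_j(z)|\le2/\lambda\}.$$
Since $|u-P|\le1/\lambda$ on $E$, we obtain
\be
\tri ae^{i\lambda u}\tri_p^p\le C\lambda^{(2p+1)\e}\Big(\sum_j\frac{|E_j|^p}{|T_j|}+\lambda^{-p}\Big).
\label{slice}
\ee
The sets $E_j$ are disjoint and $|E_j|\le|T_j|$. So the terms with $|E_j|\le12/\lambda$, together with $\lambda^{-p}$, add up to at most $C\lambda^{2-p}$. By \eqref{caps} this is at most $C\lambda^{-1}W_p(U,\lambda)$.

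Now let $|E_j|>12/\lambda$. Since $E$ has diameter less than $3$, each of the two strips whose intersection is $T_j$ has width at least $4/\lambda$. Thus $T_j$ contains a disk of radius $1/\lambda$. Moreover $|\nabla\ell_j|\le1+\sup|\nabla u|$. Otherwise $\ell_j-u$ would have derivative at least $1$ in a fixed direction, which would force $|E_j|\le12/\lambda$. With $C_1=2+\sup|\nabla u|$, the box
$$
Q_j=\big\{(z,t):z\in T_j,\ |t-\ell_j(z)|\le C_1/\lambda\big\}
$$
therefore contains a ball of radius $1/\lambda$. These boxes form a packing, with $m(U\cap Q_j)\ge|E_j|$ and $|Q_j|=2C_1|T_j|/\lambda$. So the remaining terms in \eqref{slice} also add up to at most $C\lambda^{-1}W_p(U,\lambda)$.

We have shown that $\tri ae^{i\lambda u}\tri_p^p\le C\lambda^{(2p+1)\e-1}W_p(U,\lambda)$ for large $\lambda$. The function $W_p(U,\cdot)$ is non-decreasing, and $W_p(U,1)>0$. Integrating over $|\lambda|\le R$ in \eqref{chart} and renaming $\e$ gives \eqref{upper}. This completes the proof of Theorem \ref{thm:box}. $\;\;\Box$

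\subsection{Proof of Corollary \ref{cor:exp}}

The hypersurface $\Sigma$ is of {\it finite type} if it has finite order of contact with its tangent plane at every point. In that case $|\wh\mu(\xi)|\le C|\xi|^{-\theta}$ for some $\theta>0$ depending on the support of $f$ (Theorem 2 in Section VIII.3.2 of \cite{St}). Summing over dyadic shells, we see that for finite type
\be
\int_{|\xi|\le R}|\wh\mu|^p\le C_\e R^\e\ \mbox{ for all }\e>0,\ R\ge1\quad\Longrightarrow\quad\wh\mu\in L^q\ \mbox{ for all }q>p .
\label{remove}
\ee

Suppose that $W_p(U)<\infty$ for all $U\Subset\Sigma$. At a point of infinite order contact, the tangent box $Q$ of size $r\times r\times r^k$ has $m(\Sigma\cap Q)\sim r^2$ as $r\to0$, for every fixed $k$. For $k>2p-2$ this contradicts the finiteness of $W_p$. So $\Sigma$ is of finite type, and \eqref{upper} and \eqref{remove} give $p_*\le p$. Conversely, if $p_*<p<\infty$, then $\wh\mu\in L^p$ for all $f$, and \eqref{lower} gives $W_p(U)<\infty$. $\;\;\Box$

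\subsection{The curvature criterion}

We prove Theorem \ref{thm:curv}. If $|K|^{-s}\in L^1_{\rm loc}$, then \eqref{sublevel} holds in every chart by Chebyshev's inequality. Also, $K$ cannot vanish to infinite order at any point, so $\Sigma$ is of finite type.

\medskip
i) The function \eqref{chart} decays rapidly in a cone $|\lambda|\le c|\xi'|$, where the phase has no critical point. On the rest of the shell $R\le|\xi|\le2R$ we have $|\lambda|\sim R$. Thus \eqref{avg} follows from Lemma \ref{lemma:sub} with $\sigma=s$.

\medskip
ii) Lemma \ref{lemma:sub} with $\sigma=1/n$ gives $\tri ae^{i\lambda u}\tri_p^p\le C\lambda^{-1+\e}$ for $p=1+\frac2n+\frac1{ns}$. We integrate over $|\lambda|\le R$ and apply \eqref{remove}.

\medskip
iii) The inequality $p_*\ge2+2/n$ was shown after \eqref{caps}. The condition on $K$ is sufficient for equality by ii), letting $s\to1/n$.

To prove that it is necessary, assume $p_*=2+2/n$. Then $W_p(U)<\infty$ for all $p>2+2/n$ and all $U\Subset\Sigma$, by \eqref{lower}. Let $U$ be the graph of $u$ over $V$, let $V'\subset V$ be compact, and for small $t>0$ put
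$$Z_t=\{z\in V':|\det u''(z)|\le t\}.$$
At least $t^{-n}|Z_t|$ grid cubes of side $t$ meet $Z_t$. In each of them choose a point $z_0\in Z_t$. On that cube $u''=u''(z_0)+O(t)$. The eigenvalues $\kappa_i$ of $u''(z_0)$ are bounded and $|\prod_i\kappa_i|\le t$, so $\prod_i(|\kappa_i|+t)\le Ct$.

Consider rectangles $T$ parallel to the eigenvectors of $u''(z_0)$, with sides
$$t^2(|\kappa_i|+t)^{-1/2}\le t^{3/2}.$$
They have volume $|T|\ge c\,t^{2n-1/2}$. Since $t^{3/2}\ll t$, a fixed fraction of the cube can be filled with such rectangles whose doubles are disjoint and lie in the interior of the cube. On each $T$, the function $u$ is within $Ct^4$ of an affine function. So its graph lies in a box over $T$ of volume $Ct^4|T|$. All these boxes together form a packing, and hence
$$
W_p(U)\ge c\,t^{-4}\sum_T|T|^{p-1}\ge c\,t^{-4+(2n-1/2)(p-2)}\,|Z_t| .
$$
Thus $|Z_t|\le C_p\,t^{4-(2n-1/2)(p-2)}$. As $p$ decreases to $2+2/n$, the exponent increases to $1/n$. It follows that $|K|^{-s}\in L^1_{\rm loc}$ for every $0<s<1/n$. $\;\;\Box$

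\section{Proof of the Four Denominator Estimate}\label{sec:four}

In this section all constants are universal. For $\omega\in(0,6)\setminus\{2,4\}$ let $\Sigma_\omega=\{e=\omega\}\subset\Tor^3$, with surface measure $\rd m_\omega$, and let $\rd\mu_\omega=|\nabla e|^{-1}\rd m_\omega$.

\begin{proposition}\label{prop:l4}
We have $\sup_\omega\|\wh\mu_\omega\|_{\ell^4(\bZ^3)}<\infty$.
\end{proposition}

We first deduce Theorem \ref{thm:four}. Put $\wh h(x)=\int_{\Tor^3}e^{ix\cdot k}h(k)\,\rd k$. Since $h$ is even, $\wh h$ is real and
$$
I_{\alpha,\eta}(k_0)=(2\pi)^{-3}\sum_{x\in\bZ^3}\wh h(x)^4e^{ix\cdot k_0}.
$$
The coarea formula, Minkowski's inequality and Proposition \ref{prop:l4} give
$$
\|\wh h\|_{\ell^4}\le\int_0^6\frac{\|\wh\mu_\omega\|_{\ell^4}}{|\alpha-\omega+i\eta|}\,\rd\omega\le C|\log\eta|,
$$
which is the upper bound. For $\alpha\in(0,6)$ the level set $\{e=\alpha\}$ contains a regular point of $e$, so $\wh h(0)\ge c_\alpha|\log\eta|$. Hence $I_{\alpha,\eta}(0)\ge c_\alpha'|\log\eta|^4$. $\;\;\Box$

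\subsection{The geometry of the level surfaces}

Write $c_j=\cos k_j$, $s_j=\sin k_j$ and $\kappa=3-\omega=c_1+c_2+c_3$. The Gauss curvature of $\Sigma_\omega$ is $K=\cK/|\nabla e|^4$, where
$$\cK=s_1^2c_2c_3+s_2^2c_1c_3+s_3^2c_1c_2$$
(Lemma 4.2 of \cite{ES}). Part i) of the next lemma is known \cite{ES,T}; we include the short argument.

\begin{lemma}\label{lemma:fermi}
i) If both principal curvatures of a level set of $e$ vanish at a point where $\nabla e\ne0$, then $c_1=c_2=c_3=0$.

ii) For all $\omega$ and $t>0$ we have $m_\omega\{|\cK|\le t\}\le Ct^{1/6}$. The part of this set in the region $\max_j|c_j|\le\frac12$ has measure at most $Ct^{1/2}$.
\end{lemma}

{\it Proof.} i) At such a point the bilinear form $e''={\rm diag}(c_1,c_2,c_3)$ vanishes on the tangent plane. Testing it on $(s_2,-s_1,0)$ and $(s_3,0,-s_1)$ gives
$$c_1s_2^2+c_2s_1^2=0,\qquad c_1s_2s_3=0,$$
and the same holds with permuted indices. By the first set of equations, if one $s_j$ vanishes then all do, which is excluded. The second set then gives $c_1=c_2=c_3=0$.

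ii) Substituting $s_j^2=1-c_j^2$ and $c_3=\kappa-c_1-c_2$, we find
$$
\cK=c_1c_2+(c_1+c_2-\kappa c_1c_2)(\kappa-c_1-c_2).
$$
This is a quadratic polynomial in $c_1$ with leading coefficient $\kappa c_2-1$. Therefore, uniformly in $\kappa$,
$$
\big|\{(c_1,c_2)\in[-1,1]^2:|\cK|\le t\}\big|\le Ct^{1/2}\int_{-1}^1|1-\kappa c_2|^{-1/2}\,\rd c_2\le Ct^{1/2}.
$$
We have $\rd k_1\rd k_2=|s_1s_2|^{-1}\rd c_1\rd c_2$, and this density lies in $L^{3/2}([-1,1]^2)$. By H\"older's inequality, the projection of $\Sigma_\omega\cap\{|\cK|\le t\}$ to the $(k_1,k_2)$-plane has area at most $Ct^{1/6}$. In the region $\max_j|c_j|\le\frac12$ the density is bounded, and we get $Ct^{1/2}$. The same holds for the other two coordinate projections. Each projection is at most two-to-one on $\Sigma_\omega$, so the area of a subset of $\Sigma_\omega$ is at most twice the sum of the areas of its three projections. $\;\;\Box$

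\subsection{Proof of Proposition \ref{prop:l4}}

The function $e$ has eight critical points $k_c$, all non-degenerate. As $\delta\to0$, the rescaled functions
$$e_\delta(z)=\delta^{-2}\big(e(k_c+\delta z)-e(k_c)\big)$$
converge to $\frac12\sum_j\pm z_j^2$, with all derivatives, on the annulus $|z|\sim1$. A non-degenerate quadratic form on $\bR^3$ does not vanish on a plane. So for small $\delta$ we have $|\nabla e_\delta|\sim1$ on this annulus, and the level surfaces of $e_\delta$ have a principal curvature bounded away from zero.

Choose a smooth partition of unity on the complement of the critical points as follows. For each small dyadic $\delta$ it has $O(1)$ bump functions, adapted to balls of radius $c\delta$ at distance $\sim\delta$ from a critical point. Finitely many further bump functions, adapted to balls of radius $c$, cover the rest of the torus; to these we assign $\delta=1$.

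Let $c$ be small. By the implicit function theorem, each piece of $\mu_\omega$ is then $\delta$ times the image of a measure $\nu$ of the form \eqref{chart} under the dilation by $\delta$ and a rigid motion. The bounds on $a$, $u$ and $V$ are uniform in $\omega$ and in the piece. The Fourier transform of the piece has $L^4(\bR^3)$-norm $\delta^{1/4}\|\wh\nu\|_4$. Its $\ell^4(\bZ^3)$-norm is at most a constant times this, because the Fourier transform of a measure supported in a fixed ball is reproduced by convolution with a fixed Schwartz function. After summing over dyadic $\delta\le1$, it therefore suffices to prove
\be
\|\wh\nu\|_4^4=\int_\bR\tri ae^{i\lambda u}\tri_4^4\,\rd\lambda\le C\big(1+|\log\delta|\big).
\label{piece}
\ee
Only $\lambda\ge1$ needs attention. By Lemma \ref{lemma:fermi} i) and compactness, every piece falls under one of two cases.

\bigskip\noindent
{\it Case 1: $\delta=1$ and the chart lies in the region $\max_j|c_j|\le\frac12$.} By Lemma \ref{lemma:fermi} ii), the bound \eqref{sublevel} holds with $s=\frac12$ and $\Gamma=C$. Lemma \ref{lemma:sub} with $\sigma=\frac34$ has $p=4$ and gives $\tri ae^{i\lambda u}\tri_4^4\le C\lambda^{-5/4}$. This proves \eqref{piece}.

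\bigskip\noindent
{\it Case 2: $\|u''\|\ge c'>0$ on $V$.} Van der Corput's lemma, applied locally in a direction of non-zero curvature, gives $\tri ae^{i\lambda u}\tri_\infty\le C\lambda^{-1/2}$. By Plancherel's theorem, $\tri ae^{i\lambda u}\tri_4^4\le C\lambda^{-1}$.

On the chart we have $|\nabla e|\sim\delta$, so $|\det u''|\sim\delta^2|K|\sim\delta^{-2}|\cK|\ge|\cK|$. The rescaling multiplies areas by $\delta^{-2}$. By Lemma \ref{lemma:fermi} ii), the bound \eqref{sublevel} thus holds with $s=\frac16$ and $\Gamma=C\delta^{-2}$. Lemma \ref{lemma:sub} with $\sigma=\frac16$ has $p=\frac73$. With $\e=\frac1{42}$ it gives
$$
\tri ae^{i\lambda u}\tri_4^4\le\tri ae^{i\lambda u}\tri_\infty^{5/3}\,\tri ae^{i\lambda u}\tri_{7/3}^{7/3}\le C\lambda^{-5/6}\,\delta^{-2}\lambda^{-1/3+1/42}=C\delta^{-2}\lambda^{-8/7}.
$$
We use the bound $C\lambda^{-1}$ for $\lambda\le\delta^{-14}$ and the last bound for $\lambda>\delta^{-14}$. This gives \eqref{piece}. $\;\;\Box$

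\end{document}
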